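# OBSTRUCTED LEGENDRIANS ARE STABLY LOOSE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

This paper establishes a dichotomy

$$\textit{unobstructed}\qquad\text{or}\qquad\textit{flexible}$$

for exact Lagrangian immersions in $\mathbb C^n$. Biran and Cornea [BC] showed that unobstructed immersed Lagrangians form a rigid cobordism category. They conjectured that rigidity in turn forces unobstructedness. This formalizes Eliashberg's principle that holomorphic curves account for all symplectic rigidity. We prove a stable form of this implication for the immersions themselves. If an immersion is obstructed for every choice of coefficients, then its product with a sphere of large dimension obeys an $h$-principle.

A generic exact immersion lifts to an embedded Legendrian. We therefore work with a closed connected Legendrian $\Lambda\subset J^1\mathbb R^n=\mathbb R^{2n+1}$, $n\ge1$.

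### 1.1. Outline of the dichotomy.

**1.1.1. Geometry.** The flexible Legendrians are the *loose* ones, those containing a sufficiently wide zigzag. By Murphy's $h$-principle [Mu], in dimension at least two their classification up to isotopy is a problem in homotopy theory.

For a manifold $B$, let $\Lambda\times B\subset J^1(\mathbb R^n\times B)$ be the product of $\Lambda$ with the zero section. We call $\Lambda$ *stably loose* if $\Lambda\times S^k$ is loose for all large $k$. Under an open embedding $\mathbb R^n\times S^k\subset\mathbb R^{n+k}$, this product becomes the front spinning of $\Lambda$.

**1.1.2. Algebra.** In [BC], unobstructedness is witnessed by a marking, which in Legendrian terms is an augmentation of the Chekanov–Eliashberg algebra over $\mathbb Z/2$. The absence of augmentations does not imply flexibility. Some Legendrians are detected only by representations of higher rank [Siv], by twisted coefficients [Ek], or in certain characteristics [LS]. A converse must therefore allow all coefficients at once, and sheaves make this easy to express.

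**Definition.** The Legendrian $\Lambda$ is *unobstructed* if there is a non-zero compactly supported sheaf of spectra on $\mathbb R^{n+1}$ with microsupport in $\Lambda$. Otherwise it is *obstructed*.

No finiteness or boundedness is imposed on the stalks. Over $\mathbb Z$, such sheaves correspond through [GPS] and [EL] to modules over the Chekanov–Eliashberg algebra with loop space coefficients. Our proofs do not use this correspondence.

### 1.2. Main result.

**Theorem A.** *For a closed connected Legendrian $\Lambda\subset\mathbb R^{2n+1}$ the following are equivalent.*

1. *$\Lambda$ is obstructed.*
2. *There is $k_0$ such that $\Lambda\times B$ is loose for every connected manifold $B$ of dimension at least $k_0$.*
3. *$\Lambda\times B$ is loose for some closed connected manifold $B$ of positive dimension.*

That (3) implies (1) is a familiar vanishing statement. The content is that (1) implies (2): an algebraic vanishing produces an actual zigzag. Consequently, on obstructed Legendrians every isotopy invariant that survives spinning depends only on formal data.

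**Corollary 1.2.1.** *If two obstructed Legendrians are formally isotopic, then their products with $S^k$ are Legendrian isotopic for all large $k$.*

It is enough to test with fields, and for knots with ordinary fields.

**Corollary 1.2.2.** *If $\Lambda$ is not stably loose, then it carries a non-zero compactly supported sheaf of modules over $\mathbb Q$, over some $\mathbb F_p$, or over a Morava $K$-theory. If $n=1$, one can use $\mathbb Q$ or $\mathbb F_p$.*

Theorem A does not settle the conjecture of [BC] in its axiomatic form, which concerns cobordism categories of general symplectic manifolds. Our ambient manifold is $\mathbb C^n$, and $k_0$ is not effective. For $n\ge2$ we do not know whether ordinary coefficients suffice.

### 1.3. Some details.

**1.3.1. Avoiding a crossing.** Pushing one sheet of a cusp through the other makes any Legendrian loose. This is not an isotopy, because the two sheets are tangent at one moment. We replace that moment by a detour around $\Lambda$, which exists after multiplication by $\mathbb R^l\times S^1$.

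**1.3.2. A positive loop.** Move a horizontal hyperplane by a non-negative contact flow that fixes $\Lambda$. Its sheaves converge to a sheaf with microsupport in $\Lambda$, hence to zero if $\Lambda$ is obstructed. In terms of generating families, superlevel sets become stably null-homotopic inside later ones.

These null-homotopies can be realized by embedded discs, and it is here that spectra are needed. The discs give a loop of generating families that meets $\Lambda$ only while moving upwards. The suspension of this loop misses $\Lambda\times S^1$.

**1.3.3. Making room.** The detour must also avoid the neighbouring sheets. We arrange this by passing to the cone over $\Lambda$, which has no Reeb chords. There the detour has bounded height, and the other sheets can be moved arbitrarily far away.

### 1.4. Structure of the paper.

Section 2 proves a geometric criterion for looseness, Theorem B. Section 3 translates obstructedness into a statement about generating families. Section 4 verifies the criterion and proves the results above. Section 5 discusses earlier work and open questions.

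## 2. Linking discs and loose Legendrians.

### 2.1. Basic notions.

The contact form on $J^1N=T^*N\times\mathbb R$ is $dz-p\,dx$. We write $j^1f$ for the $1$-jet graph of $f$, and $\overline{\mathcal C}$ for the projection of a Legendrian $\mathcal C$ to $T^*N$. Legendrian isotopies are constant outside a compact set, so they extend to contact isotopies.

A *loose chart* for a Legendrian of dimension $d\ge2$ is a domain in which it is the product of

- a standard zigzag arc in $\{|x_1|,|p_1|\le1,\ |z|\le a\}$, and
- the zero section of $\{|x'|\le b,\ |p'|\le c\}\subset T^*\mathbb R^{d-1}$, where $a<bc$.

A connected Legendrian is *loose* if it has a loose chart. Near a cusp edge, the *stabilization* over a compact domain is obtained by pushing the lower sheet through the upper one over that domain. We use three facts. The first two are from [Mu]; see also [CE, §2].

- **(L1)** A stabilization over a non-empty domain is loose. It is formally isotopic to the original Legendrian if the domain has Euler characteristic zero.
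- **(L2)** Closed loose Legendrians that are formally isotopic are Legendrian isotopic.
- **(L3)** If $\mathcal C$ is loose, so are $\mathcal C\times\mathbb R$ and $\mathcal C\times S^1$. Indeed, the new cotangent factor contains rectangles of any area.

### 2.2. The criterion.

In the next statement the zero section plays the role of a linking disc for $\mathcal C$.

**Theorem B.** *Let $\mathcal C\subset J^1\mathbb R^m$, $m\ge1$, be a connected Legendrian whose projection to $T^*\mathbb R^m=\{(y,p)\}$ is a proper embedding. Assume:*

*i. $\overline{\mathcal C}$ meets the zero section transversely at the origin and, for some $\delta>0$, meets the cone $\{|p|\le\delta|y|\}$ nowhere else.*

*ii. For some nondegenerate quadratic form $Q$ on $\mathbb R^l$, $l\ge1$, a compactly supported Hamiltonian isotopy $\Phi_s$ of $T^*(\mathbb R^m\times\mathbb R^l\times S^1)$ disjoins the graph of $dQ$ from $\overline{\mathcal C}\times\mathbb R^l\times S^1$.*

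*Then $\mathcal C\times\mathbb R^l\times S^1$ is loose.*

We first make two normalizations. A linear shear of $T^*\mathbb R^l$ that fixes the zero section takes the graph of $dQ$ to that of $d(-|u|^2)$. So we may assume $Q(u)=-|u|^2$.

Near the origin we have $\overline{\mathcal C}=\{y=\nabla\psi(p)\}$, with $\psi$ vanishing to second order. Up to sign, the flow of a cut-off of $\frac14|p|^2-\psi(p)$ fixes the zero section and takes this germ to $\{p=2y\}$. Both hypotheses are preserved, with a smaller $\delta$. So we may assume that $\mathcal C=j^1|y|^2$ near the origin and that $\delta<1$.

Put $\mathcal C'=\mathcal C\times\mathbb R^l$ and $w=(y,u)\in\mathbb R^m\times\mathbb R^l$.

### 2.3. Saucers and surgery.

Fix $\kappa:[0,2]\to[0,1]$, smooth and positive on $[0,2)$, equal to $1$ on $[0,1]$ and to $(2-r)^{3/2}$ near $r=2$. Fix $R\ge2$ with $|\kappa'|\le\delta R^2$.

Call a smooth function $q:\mathbb R^l\to\mathbb R$ *admissible* if $q=-|u|^2$ near $0$ and for $|u|\ge1$, and if $|q|\le1$ for $|u|\le1$. The *saucer* $\mu(q)$ is the Legendrian sphere with front

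$$z=q(u)+1\pm\kappa(|w|/R),\qquad |w|\le2R .$$

Over $\{|w|\le R\}$ its two sheets are $q$ and $q+2$. Let $\mu^\lambda(q)$ be its image under the dilation $(w,p,z)\mapsto(\lambda w,\lambda p,\lambda^2z)$.

**Lemma 2.3.1.** *For every $\lambda>0$, the saucer $\mu^\lambda(q)$ meets $\mathcal C'$ only on its lower sheet, over the points $(0,\lambda u)$ with $q(u)=0$ and $dq(u)=0$.*

*Proof.* By the choice of $R$, the $y$-component of the momentum on the saucer has norm at most $\delta|y|$. The dilation preserves this condition. By hypothesis i, an intersection point therefore has $y=0$. It also has $z=0$, and its $u$-momentum vanishes.

We may now take $\lambda=1$. For $|u|\ge R$ both sheets are negative. For $|u|\le R$ the upper sheet vanishes only where $|u|^2=2$, and it is not critical there. ∎

Let $\mu$ be a Legendrian that equals $j^1(-|u|^2)$ near the origin and meets $\mathcal C'$ nowhere else. Fix a function $\sigma$ on $[1,2]$, smooth and positive on $(1,2]$, equal to $(r-1)^{3/2}$ near $1$ and to $r^2/2$ near $2$.

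For small $\epsilon$, delete from $\mathcal C'\cup\mu$ the two graphs $|y|^2$ and $-|u|^2$ over $\{|w|<2\epsilon\}$. Insert the front

$$z=\tfrac12\bigl(|y|^2-|u|^2\bigr)\pm\epsilon^2\sigma(|w|/\epsilon),\qquad \epsilon\le|w|\le2\epsilon .$$

The result is a Legendrian $\mathcal C'\#\mu$, in which the two sheets are joined by a cusp edge around a small hole. The change takes place in an arbitrarily small neighbourhood of the origin. Hence an isotopy of $\mu$ that is fixed near the origin, and creates no other intersection with $\mathcal C'$, induces an isotopy of $\mathcal C'\#\mu$. The same holds with an additional factor $S^1$.

Fix $u_0$ with $|u_0|=\frac12$, and put $c=10^{-2}$. Choose an admissible $q_0$, negative away from $0$, with

$$q_0=-c-|u-u_0|^2\quad\text{for }|u-u_0|\le\tfrac14 .$$

Let $\beta\ge0$ be a non-increasing function of $|u-u_0|$, equal to $1$ up to $\frac18$ and to $0$ from $\frac15$ on. Set

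$$q_r=q_0+2cr\beta,\qquad r\in[0,1].$$

The only critical zeros of $q_r$ are $u=0$ and, when $r=\frac12$, the point $u_0$. So we can define

$$\mathcal C_i^\lambda=\mathcal C'\#\mu^\lambda(q_i),\qquad i=0,1.$$

The dilation preserves $j^1(-|u|^2)$. By Lemma 2.3.1, *the isotopy class of $\mathcal C_i^\lambda$ does not depend on $\lambda$.* We study it first for small $\lambda$ and then for large $\lambda$.

### 2.4. Small saucers.

**Lemma 2.4.1.** *The Legendrian $\mathcal C_0^\lambda$ is isotopic to $\mathcal C'$, and $\mathcal C_1^\lambda$ is loose.*

*Proof.* The dilation preserves $j^1|y|^2$, and as $\lambda\to0$ it shrinks every compact set to the origin. It is therefore enough to treat the model case $\mathcal C=j^1|y|^2$, $\lambda=1$.

For the first claim, deform $q_0$ linearly to $-|u|^2$. By Lemma 2.3.1 this gives an isotopy of $\mathcal C_0^1$. Now subtract $|y|^2$ from all fronts. The result is rotationally symmetric in $w$. With $r=|w|$, its profile runs as follows.

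- It starts at $r=0$ and descends along $z=-r^2+1+\kappa(r/R)$ to a cusp at $r=2R$.
- It returns along $z=-r^2+1-\kappa(r/R)$, which is negative, to a cusp at $r=\epsilon$.
- It leaves along $z=0$, crossing the first branch once, at $r=\sqrt2$.

This is the kink of the first Legendrian Reidemeister move. Removing it by an isotopy supported in $\{r>0\}$ and rotating, we reach the graph of a compactly supported function. That graph is isotopic to the zero section.

For the second claim, consider $\Omega=\{|y|<\frac12,\ |u|<1\}$. Over $\Omega$ the upper sheet of the saucer lies in $\{z\ge1\}$. Below that level there are just the two sheets $|y|^2$ and $q_1(u)$, joined by the cusp edge around the hole. They cross transversely over the boundary of the ball

$$\{|y|^2+|u-u_0|^2\le c\},$$

and nowhere else.

Let $d$ be the difference of these two sheets, negative in the ball. Keep the sheet $|y|^2$ fixed, and vary $d$ away from the cusp edge and from $\partial\Omega$. This is a Legendrian isotopy as long as $d>-\frac12$ and $0$ remains a regular value. In this way we can slide the ball next to the cusp edge and make the two sheets standard there. The result is a stabilization, which is loose by (L1). ∎

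### 2.5. Large saucers and the proof of Theorem B.

Suppose $\Phi_s$ is supported over $\{|w|\le a\}\times S^1$. Translate it by $\lambda u_0$ in the $u$-direction; this translation preserves $\mathcal C'$. The new isotopy is supported over

$$V=\{|w-(0,\lambda u_0)|\le a\}\times S^1 .$$

It disjoins the graph $\Gamma$ of $d(-|u-\lambda u_0|^2)$ from $\overline{\mathcal C'}\times S^1$. Its contact lift $\widehat\Phi_s$ is the identity away from $V$, and it changes $z$ by an amount bounded independently of $\lambda$. The function $z$ is also bounded, independently of $\lambda$, on the part of $\mathcal C'\times S^1$ above the support of $\Phi_s$.

Put $\mu_r=\mu^\lambda(q_r)\times S^1$ and take $\lambda>8a$. Over $V$, the Legendrian $\mu_r$ consists of the $1$-jets of

$$-|u-\lambda u_0|^2+\lambda^2c(2r-1)\qquad\text{and}\qquad-|u-\lambda u_0|^2+\lambda^2c(2r-1)+2\lambda^2 .$$

Both project to $\Gamma$. Now join $\mu_0$ to $\mu_1$ in three steps.

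1. Follow $\widehat\Phi_s(\mu_0)$ for $s$ from $0$ to $1$.
2. Follow $\widehat\Phi_1(\mu_r)$ for $r$ from $0$ to $1$.
3. Follow $\widehat\Phi_s(\mu_1)$ for $s$ from $1$ to $0$.

In the first and third steps, the moving part of the saucer has $|z|\ge c\lambda^2-\mathrm{const}$. For large $\lambda$ it therefore misses $\mathcal C'\times S^1$. In the second step, the part over $V$ projects to $\Phi_1(\Gamma)$, so it also misses $\mathcal C'\times S^1$. Away from $V$, Lemma 2.3.1 shows that the only intersection is the fixed circle $\{0\}\times S^1$.

Hence $\mathcal C_0^\lambda\times S^1$ and $\mathcal C_1^\lambda\times S^1$ are isotopic. By Lemma 2.4.1 and (L3), the first is isotopic to $\mathcal C'\times S^1$ and the second is loose. ∎

## 3. Wrapped sheaves and generating families.

### 3.1. Sheaves of spectra.

We identify $(x,p,z)\in J^1N$ with the ray spanned by $dz-p\,dx$ in $T^*(N\times\mathbb R)$. Microsupports are understood up to the zero section. The constant sheaf on a closed set $Z$ with stalk the sphere spectrum is denoted $\mathbb S_Z$. Thus $\mathbb S_{\{z\ge f\}}$ has microsupport $j^1f$.

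The following results of [KS] and [GKS] hold for sheaves of spectra; see [RS], [JT] and [Kuo].

- **(S1)** The sheaves with microsupport in a given closed cone are stable under limits and colimits. A sheaf whose microsupport is the zero section is locally constant. The estimates of [KS, §5.4] for direct and inverse images hold.
- **(S2)** Let $\phi_s$ be the flow of a contact Hamiltonian $h_s$ on $J^1N$ that is constant outside a compact set. Let $\mathcal F_0$ have microsupport in a closed set $Z\subset J^1N$ on which $p$ is bounded. Then $\mathcal F_0$ extends uniquely over any interval of $s$ containing $0$ to a sheaf with microsupport in
$$\{\tau(dz-p\,dx-h_s\,ds):\ \tau\ge0,\ (x,p,z)\in\phi_s(Z)\}.$$
The slice $\mathcal F_s$ has microsupport in $\phi_s(Z)$. The functor $\mathcal F_0\mapsto\mathcal F_s$ is invertible and preserves compact supports.
- **(S3)** If the $ds$-component of the microsupport is non-positive, there are natural continuation maps $\mathcal F_s\to\mathcal F_{s'}$ for $s\le s'$. They commute with direct images with proper support. They are all isomorphisms exactly when the sheaf is constant in $s$. For constant sheaves on a decreasing family of closed sets they are the restriction maps.

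We also apply (S3) with $-z$ in place of $s$. By (S2), being obstructed is invariant under Legendrian isotopy.

### 3.2. The wrapped sheaf.

Choose a smooth $h:J^1\mathbb R^n\to[0,1]$ that vanishes exactly on $\Lambda$ and equals $1$ outside a compact set. Let $\phi_s$ be its contact flow. For $t\in[-1,1]$, let $\mathcal F^t$ be the extension of $\mathbb S_{\{z\ge t\}}$ given by (S2).

**Lemma 3.2.1.** *If $\Lambda$ is obstructed, then $\operatorname{colim}_{s\to\infty}\mathcal F^t_s=0$ for every $t$.*

*Proof.* Choose $C$ so that $h=1$ wherever $|p|\ge C$ or $|x|\ge C$. The flow preserves $\{|p|\le C\}$. So the microsupport of $\mathcal F^t$ lies in

$$Z=\{\tau(dz-p\,dx-h\,ds):\ \tau\ge0,\ |p|\le C\}.$$

This set is closed and invariant under translation in $s$.

Let $\mathcal G$ be the colimit, along continuation maps, of the translates of $\mathcal F^t$ by $s\mapsto s+j$, $j\in\mathbb N$. By (S1) its microsupport lies in $Z$. Its continuation maps are isomorphisms, by cofinality. Hence $\mathcal G$ is the pull-back of $\mathcal G_0=\operatorname{colim}_s\mathcal F_s^t$, and the $ds$-component of its microsupport vanishes. It follows that $\mathcal G_0$ has microsupport in $\{h=0\}=\Lambda$.

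Over $\{|x|>C\}$ we have $\mathcal F^t_s=\mathbb S_{\{z\ge t+s\}}$, so $\mathcal G_0$ vanishes there. It is locally constant outside a large ball, and thus has compact support. Since $\Lambda$ is obstructed, $\mathcal G_0=0$. ∎

### 3.3. Monotone generating families.

A point $(x,\xi)$ is *fibre-critical* for a function $S(x,\xi)$ if $\partial_\xi S=0$. It *generates* the point $(x,\partial_xS,S)\in J^1\mathbb R^n$.

**Lemma 3.3.1.** *For each $s^*>0$ there are an indefinite nondegenerate quadratic form $Q$ on some $\mathbb R^l$ and a smooth family $S_{s,t}(x,\xi)$, with $s\in[0,s^*]$ and $t\in[-1,1]$, such that:*

*i. $S_{s,t}$ generates $\phi_s(j^1t)$. At a fibre-critical point, $\partial_sS$ is the value of $h$ at the generated point.*

*ii. $S_{0,t}=t+Q$, and $\partial_sS\ge0$ everywhere.*

*iii. $S_{s,t}-t-Q$ vanishes for large $|\xi|$ and is bounded together with its first derivatives.*

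*Proof.* This is Chekanov's construction [Che], with attention to monotonicity. For small $s$, the flow takes the $1$-jet of each affine function $\eta\cdot x+e$ to the $1$-jet of a function $A_s(x;\eta,e)$. We have $\partial_sA_s=h(j^1A_s)\in[0,1]$.

In the source coordinates $(x_0,\eta,e)$ the contact form is $de+x_0\,d\eta$. In the target coordinates $(x,\eta,e)$ it is $\partial_eA\,de+\partial_\eta A\,d\eta$. Comparing the two gives

$$\partial_eA>0,\qquad x_0=\partial_\eta A/\partial_eA .$$

Suppose $S$ generates a Legendrian. Consider $A_s\bigl(x;\eta,S(x',\xi)-\eta\cdot x'\bigr)$, with fibre variables $(x',\eta,\xi)$. Its fibre-critical equations are $\partial_\xi S=0$, $\eta=\partial_{x'}S$ and $x_0=x'$. So it generates the image of that Legendrian under $\phi_s$.

Put $\Theta_s(x,\eta,\zeta)=A_s(x;\eta,\zeta-\eta\cdot x)$. This function is non-decreasing in $s$ and increasing in $\zeta$. It equals $\zeta+s$ outside a compact set. For large $N$ define

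$$\zeta_0=t,\qquad \zeta_j=\Theta_{s/N}\bigl(x-v_{j+1}-\dots-v_N,\ \eta_j,\ \zeta_{j-1}+\eta_j\cdot v_j\bigr),\quad 1\le j\le N.$$

Then $\zeta_N$ generates $\phi_s(j^1t)$, with fibre variables $\xi=(v_j,\eta_j)_j$. It is non-decreasing in $s$. At $s=0$ it equals $t+Q$, where $Q=\sum\eta_j\cdot v_j$, and the difference $\zeta_N-t-Q$ is bounded. Moreover

$$\partial_{\eta_j}\zeta_N=a_jv_j+O(1),\qquad \partial_{v_j}\zeta_N=a_j\eta_j+O(1),$$

where each $a_j$ lies between two positive constants.

We may therefore multiply $\zeta_N-t-Q$ by a cut-off function of $\xi$ at a large radius without changing the fibre-critical points. This gives $S$. Finally, along a flow line $(x(s),p(s),z(s))$ we have $\partial_sS=\dot z-p\,\dot x=h$. ∎

### 3.4. Superlevel sets.

Let $\pi$ be the projection along $\mathbb R^l$. Since $S$ is standard for large $\xi$, the direct image estimate applies to $\pi_!\mathbb S_{\{z\ge S_{s,t}\}}$. By property i, this sheaf has the microsupport required in (S2). At $s=0$ it is a shift of $\mathbb S_{\{z\ge t\}}$. By uniqueness it is $\mathcal F^t$, up to shift. Put

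$$U_s(x,t,z)=\{\xi:\ S_{s,t}(x,\xi)>z\}.$$

By Poincaré duality on $\mathbb R^l$, the stalk of $\mathcal F^t_s$ at $(x,z)$ is a fixed shift of the suspension spectrum of the homotopy cofibre $\mathbb R^l/U_s(x,t,z)$. The continuation maps in $s$ and in $-z$ are induced by inclusions of these sets.

Call such an inclusion *stably null* if the induced map of spectra is null. This property depends only on $\mathcal F^t$, and not on the generating family.

**Lemma 3.4.1.** *Assume that $\Lambda$ is obstructed. Fix $s\ge0$, $\delta>0$ and a compact set of triples $(x,t,z)$. There is $s'>s$ such that*

$$U_s(x,t,z+\delta)\subset U_{s'}(x,t,z)$$

*is stably null for all these triples.*

*Proof.* Fix one triple. Choose a regular value $z'\in(z,z+\delta)$ of $S_{s,t}(x,\cdot)$. The set $U_s(x,t,z')$ has the homotopy type of a finite complex. By Lemma 3.2.1, its inclusion in $U_{s'}(x,t,z')$ is stably null for large $s'$.

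Compute with one generating family defined up to time $s'$. By property iii, for all nearby triples the inclusion in the statement factors through this one. We conclude by compactness, since increasing $s'$ preserves the conclusion. ∎

## 4. From algebra to geometry and back.

In §§4.1–4.3 the Legendrian $\Lambda$ is obstructed. After an isotopy, it meets $\{p=0\}$ transversely in a non-empty set of points with distinct values of $z$. Move the lowest of these points to the origin and rescale. Then

$$\Lambda\cap\{p=0,\ z\le1\}=\{0\}.\tag{1}$$

We choose $h$ and $\phi_s$ for this position of $\Lambda$.

Let $\Delta$ be the closed ball of radius $\frac14$ about the origin of $\mathbb R^n\times\mathbb R=\{(x,t)\}$. Choose a smooth function $b(x,t)$, supported in the ball of radius $\frac12$, with

$$b(0,0)>0,\qquad b<0\ \text{ on }\partial\Delta,\qquad b\le0\ \text{ outside }\Delta .$$

By (1), after multiplying $b$ by a small constant we have, for $|t|\le1$ and $r\in[0,1]$,

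$$(x,\ r\,\partial_xb,\ t+rb)\in\Lambda\quad\Longrightarrow\quad b(x,t)>0.\tag{2}$$

### 4.1. Geometrization of null-homotopies.

We may add to a generating family a nondegenerate quadratic form in new variables. Properties i and ii of Lemma 3.3.1 persist, and so does the boundedness in iii. We choose linear coordinates in which $Q=|\xi_+|^2-|\xi_-|^2$.

**Lemma 4.1.1.** *For a suitable $s^*$, and after adding variables, there is a smooth family of diffeomorphisms $\Psi^r_{x,t}$ of $\mathbb R^l$, $r\in[0,1]$, with $\Psi^0=\mathrm{id}$ and*

$$S_{s^*,t}\bigl(x,\Psi^1_{x,t}(\xi_+,0)\bigr)>t+b(x,t)\qquad\text{for all }(x,t)\in\Delta\text{ and all }\xi_+ .$$

*The family is the identity outside a compact subset of $\operatorname{int}\Delta\times\mathbb R^l$.*

*Proof.* Write $\omega=(x,t)$. Choose $\delta>0$ with $3(n+2)\delta<-b$ on $\partial\Delta$. Put

$$z_j(\omega)=t+b(\omega)+3(n+2-j)\delta,\qquad 0\le j\le n+2.$$

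By Lemma 3.4.1 there are times $0=s_0<s_1<\dots<s_{n+2}=s^*$ such that the inclusions

$$U_{s_j}\bigl(\omega,z_j(\omega)-\delta\bigr)\subset U_{s_{j+1}}\bigl(\omega,z_j(\omega)-2\delta\bigr)\tag{3}$$

are stably null for all $\omega\in\Delta$. Fix one generating family defined up to time $s^*$. Let $i_0$ be the positive index of its quadratic form.

Add a positive definite form in $N$ new variables. Up to homotopy, and compatibly with inclusions, this replaces each superlevel set $U$ by the join $U*S^{N-1}$. This join is $(N-1)$-connected. By the Freudenthal theorem, (3) is now zero on homotopy groups in degrees at most $2N-2$. The new positive index is $i=i_0+N$, and we take $N$ so large that $i+n\le2N-2$.

Set $W_j(\omega)=U_{s_j}(\omega,z_j(\omega))$. These sets increase with $j$. Triangulate $\Delta$ so finely that, for each simplex $\sigma$ and each $\omega_0\in\sigma$, the inclusion

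$$\bigcup_{\omega\in\sigma}W_j(\omega)\ \subset\ \bigcap_{\omega\in\sigma}W_{j+1}(\omega)\tag{4}$$

holds and factors through (3) at $\omega_0$. This is possible because $S-Q$ has bounded derivatives.

Let $D\subset\mathbb R^i$ be a large ball. Define $f(\omega,\xi_+)=(\xi_+,0)$ when $\omega\in\partial\Delta$ or $\xi_+\notin\operatorname{int}D$. These values lie in $W_0(\omega)$. For $\omega\in\partial\Delta$ this holds because $z_0(\omega)<t$.

Extend $f$ over the remaining cells $\sigma\times D$ by induction on $j=\dim\sigma$, with values in $W_{j+1}(\omega)$. The boundary of such a cell is a sphere of dimension $j+i-1\le i+n$. It is mapped into the left side of (4), so it bounds in the right side, and the induction continues.

We obtain a map $f:\Delta\times\mathbb R^i\to\mathbb R^l$ with $f(\omega,\xi_+)\in W_{n+2}(\omega)$. This condition is open. So we may take $f$ smooth, and standard outside a compact subset of $\operatorname{int}\Delta\times\mathbb R^i$.

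Now add a negative definite form in enough variables that $l>2i+n+3$. By general position, a small compactly supported perturbation turns the linear homotopy from the standard inclusion to $f$ into a family of embeddings of $\mathbb R^i$, parametrized by $\Delta\times[0,1]$. The isotopy extension theorem gives $\Psi$. ∎

### 4.2. A positive loop.

**Proposition 4.2.1.** *There are a nondegenerate quadratic form $Q$ on $\mathbb R^l$ and a smooth function $G(x,t,\xi,\theta)$ on $\mathbb R^n\times\mathbb R\times\mathbb R^l\times S^1$ with the following properties. The difference $G-t-Q$ has compact support contained in $\{|t|<1\}$. For $t\le1$,*

$$\partial_\xi G=0\ \text{ and }\ (x,\partial_xG,G)\in\Lambda\quad\Longrightarrow\quad\partial_\theta G>0 .$$

*Proof.* Take $S$ and $\Psi$ from Lemma 4.1.1. Let $\chi:\mathbb R\to[0,1]$ equal $1$ on $[-\frac12,\frac12]$ and be supported in $(-\frac34,\frac34)$. Put $S^*=S_{s^*\chi(t),\,t}$, extended by $t+Q$ for $|t|\ge1$.

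*Step 1. A pointwise inequality.* Let $Q'=\nu|\xi_+|^2-\nu^{-1}|\xi_-|^2$. We claim that, for small $\nu>0$,

$$t+b+Q'\ \le\ S^*\circ\Psi^1\tag{5}$$

everywhere. Outside $\Delta$ this holds because $b\le0$, $\Psi=\mathrm{id}$ and $S^*\ge t+Q\ge t+Q'$.

Over $\Delta$, the function $E=S^*\circ\Psi^1-t-b$ is positive on $\{\xi_-=0\}$ and satisfies $E\ge Q-C$ for some constant $C$. Suppose $E<Q'$ at a sequence of points with $\nu\to0$. Along this sequence,

$$(1-\nu)|\xi_+|^2+(\nu^{-1}-1)|\xi_-|^2\le C.$$

So $\xi_+$ is bounded and $\xi_-\to0$, while $E<\nu|\xi_+|^2\to0$. This contradicts the positivity of $E$ on $\{\xi_-=0\}$.

*Step 2. A loop.* Concatenate the following five paths of functions, with smooth junctions.

1. The path $t+rb+Q$, for $r$ from $0$ to $1$.
2. The linear path from $t+b+Q$ to $t+b+Q'$.
3. The linear path from $t+b+Q'$ to $S^*\circ\Psi^1$.
4. The path $S^*\circ\Psi^r$, for $r$ from $1$ to $0$.
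5. The path $S_{s\chi(t),\,t}$, for $s$ from $s^*$ to $0$.

This is a loop $G^0$, parametrized by $\theta\in S^1$. Call the value of $\partial_\theta G^0$ at a fibre-critical point its *speed*.

The speed is zero on the second and fourth paths. It is non-negative on the third, by (5). On the fifth it is at least $-Ch(P)$, where $P$ is the generated point, by Lemma 3.3.1. On the first it is $\dot r\,b$.

Each function in the loop is a diagonal nondegenerate quadratic form plus a function that is bounded, with bounded fibre derivative, for $|t|\le1$. A linear change of $\xi$ depending on $\theta$ makes this form equal to $Q$. Such a change affects neither generated points nor speeds. After it, $G^0=t+Q$ for $|t|\ge\frac34$.

*Step 3. Making the speed positive.* Let $J\subset S^1$ be a closed arc inside the first path on which $\dot r>0$. Choose $\vartheta:S^1\to\mathbb R$ with $\vartheta'=1$ outside $J$. Let $\chi_1(t)$ equal $1$ on $[-\frac34,\frac34]$ and be supported in $(-1,1)$. Set

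$$G=G^0+\epsilon\,\vartheta(\theta)\chi_1(t).$$

Suppose a fibre-critical point of $G$, with $t\le1$, generates a point of $\Lambda$. The point $P$ that it generates for $G^0$ is then at distance $O(\epsilon)$ from $\Lambda$. For $|t|\ge\frac34$ we would have $P=(x,0,t)$, which (1) excludes when $\epsilon$ is small. So $\chi_1(t)=1$.

If $\theta\notin J$, the speed of $G$ is at least $\epsilon-Ch(P)$. Since $h\ge0$ vanishes on $\Lambda$, we have $h(P)=O(\epsilon^2)$, and the speed is positive.

If $\theta\in J$, then (2) and compactness bound $\dot r\,b$ below by a positive constant, for all small $\epsilon$. The speed is again positive.

*Step 4. Compact support.* Multiply $G-t-Q$ by a cut-off function of $x$ that equals $1$ near the projection of $\Lambda$. Then multiply it by a cut-off function of $\xi$ at a large radius, which creates no fibre-critical points. Neither operation affects the required implication. ∎

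### 4.3. Disjoining a linking disc.

Consider the points with $t\le1$ and $\partial_\xi G=\partial_\theta G=0$. The points $(x,\partial_xG,G)$ that they generate form a closed set. By Proposition 4.2.1 this set is disjoint from $\Lambda$, so it lies at a positive distance from $\Lambda$.

Given $\epsilon>0$, choose a smooth non-decreasing function $t(\tau)$ on $\mathbb R_+=(0,\infty)$ such that:

- $t=-\tau^{-2}$ for small $\tau$, and $t=1$ for large $\tau$;
- $t(1)=0$ and $t'(1)>0$;
- $\tau t'(\tau)\le\epsilon$ wherever $t\ge-1$.

Let $g$ be a primitive of $t(\tau)$. The contactomorphism of $J^1(\mathbb R^n\times\mathbb R_+)$ defined by $j^1f\mapsto j^1(\tau f-g)$ takes $\Lambda\times\mathbb R_+$ to a Legendrian $\mathcal C$ with projection

$$\overline{\mathcal C}=\bigl\{\bigl(x,\tau;\ \tau p,\ z-t(\tau)\bigr):\ (x,p,z)\in\Lambda,\ \tau>0\bigr\}.$$

This projection is properly embedded. We identify the base with $\mathbb R^{n+1}$ by

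$$y=(x,\ \tau^{1/2}-\tau^{-1/2}).$$

**Lemma 4.3.1.** *For small $\epsilon$, the Legendrian $\mathcal C$ satisfies the hypotheses of Theorem B.*

*Proof.* By (1), $\overline{\mathcal C}$ meets the zero section only at $x=0$, $\tau=1$. The intersection is transverse, because $\Lambda$ is transverse to $\{p=0\}$ and $t'(1)>0$.

In the coordinates $y$, the momentum on $\overline{\mathcal C}$ is

$$\Bigl(\tau p,\ \ \frac{2\,(z-t(\tau))}{\tau^{-1/2}+\tau^{-3/2}}\Bigr),$$

and $x$ is bounded. For large $\tau$ we have $|y|\sim\tau^{1/2}$. The momentum then has norm at least a constant times $\tau^{1/2}$, since $(p,z-1)$ does not vanish on $\Lambda$. For small $\tau$ we have $|y|\sim\tau^{-1/2}$, and the last component is asymptotic to $2\tau^{-1/2}$. In between, compactness and transversality give the required bound. This proves hypothesis i.

For hypothesis ii, put

$$F(x,\tau,\xi,\theta)=\tau\bigl(G(x,t(\tau),\xi,\theta)-t(\tau)\bigr).$$

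Suppose the graph of $dF$ meets $\overline{\mathcal C}\times\mathbb R^l\times S^1$. Then $\partial_\xi G=\partial_\theta G=0$ and

$$\bigl(x,\ \partial_xG,\ G+\tau t'(\tau)(\partial_tG-1)\bigr)\in\Lambda .$$

The function $\partial_tG-1$ has compact support in $\{|t|<1\}$, so the correction term is $O(\epsilon)$. For small $\epsilon$ this contradicts the first paragraph of this subsection.

Outside a compact set, $F=\t Q$ with $\t=\tau$; that is, $F=\tau Q(\xi)$. The change of variables $u=\tau^{1/2}\xi$ preserves $\overline{\mathcal C}\times\mathbb R^l\times S^1$ and turns this into $Q(u)$. The graphs of $d\bigl(Q+s(F-Q)\bigr)$, $s\in[0,1]$, form a compactly supported exact Lagrangian isotopy. It extends to the required Hamiltonian isotopy. ∎

### 4.4. Proof of Theorem A.

*(1) implies (2).* By Lemma 4.3.1 and Theorem B, $\mathcal C\times\mathbb R^l\times S^1$ is loose. The map $j^1f\mapsto j^1(\tau f-g)$ is also a contactomorphism over the full base. Hence $\Lambda\times B_0$ is loose, where

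$$B_0=\mathbb R_+\times\mathbb R^l\times S^1 .$$

The manifold $B_0$ is diffeomorphic to an open subset of $\mathbb R^{l+2}$. So every $B$ of dimension at least $l+2$ contains an open subset $B_0\times\mathbb R^j$. By (L3), $\Lambda\times B$ has a loose chart over this subset.

*(2) implies (3).* Take for $B$ a sphere.

*(3) implies (1).* Let $\mathcal F$ be compactly supported with microsupport in $\Lambda$, and pull it back to $\mathbb R^n\times B\times\mathbb R$. By (L1) and (L2), $\Lambda\times B$ is isotopic to a stabilization made along a cusp edge of its front. Let $\mathcal F'$ be the sheaf transported by (S2).

Follow the two sheets from the cusp to their first crossing. Let $X$, $Y$ and $Z$ be the stalks above, between and below them. Let $Y'$ be the stalk between them just after the crossing. We use the local conditions of [STZ, §3]. The cusp makes $X\to Z$ an isomorphism, and the crossing makes the square formed by $X,Y,Y',Z$ cartesian. Thus

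$$0=\operatorname{fib}(X\to Z)\simeq\operatorname{fib}(X\to Y)\oplus\operatorname{fib}(X\to Y').$$

So a microstalk of $\mathcal F'$ vanishes. Microstalks are locally constant, up to shift, along a connected Legendrian. Hence $\mathcal F'$ is locally constant. Having compact support, it is zero, and so is $\mathcal F$. ∎

### 4.5. Proofs of the corollaries.

Corollary 1.2.1 follows from Theorem A and (L2), since a formal isotopy can be multiplied by $S^k$.

For Corollary 1.2.2 we may assume that the front of $\Lambda$ is generic. Let $\mathcal S$ be the category of compactly supported sheaves with microsupport in $\Lambda$. By Theorem A, it is non-zero. It is closed under limits and colimits, since all its objects vanish outside one fixed ball.

For a point $a$ off the front, the stalk at $a$ is computed by sections over a small ball. It is therefore corepresented by an object $P_a\in\mathcal S$. A sheaf in $\mathcal S$ that vanishes off the front is zero, because each stalk equals the stalk just above it. So some $P_a$ is non-zero.

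The stalk of $P_a$ at $a$ is then the non-zero ring spectrum $\operatorname{End}(P_a)$. By the nilpotence theorem [HS], every non-zero ring spectrum has non-zero $K$-homology for some $K$ among $\mathbb Q$, the $\mathbb F_p$ and the Morava $K$-theories. The sheaf $K\otimes P_a$ proves the first assertion.

Now let $n=1$, and suppose that $K$ is a Morava $K$-theory. Its homotopy ring $\mathbf k=\mathbb F_p[v^{\pm1}]$ is a graded field concentrated in even degrees. Every $K$-module has the form $M\oplus M'[1]$ with $M$ and $M'$ even. The mapping spaces between even modules have trivial $\pi_1$.

Hence $(M,M')\mapsto M\oplus M'[1]$ gives a section of the functor from the homotopy $2$-category of $K$-modules to the homotopy category. This $2$-category is thus the split extension of graded $\mathbf k$-modules by the bimodule of maps of degree one. The same description holds for differential graded $\mathbf k$-modules, so the two homotopy $2$-categories are equivalent. This is a simple case of Franke's algebraicity; see [PP].

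Choose a regular cell decomposition of the plane adapted to the front. By [STZ, §3], our sheaves are functors on its face poset that send certain cells to zero, certain arrows to isomorphisms and certain squares to cartesian squares. The nerve of this poset has dimension two. So a functor to a homotopy $2$-category lifts to the underlying $\infty$-category.

The conditions also depend only on the homotopy $2$-category. Indeed, a square in a stable category is cartesian if and only if, for each test object, the comparison map to the homotopy fibre product of mapping spaces is bijective on $\pi_0$.

We thus obtain a non-zero sheaf of differential graded $\mathbf k$-modules. Forgetting $v$ gives a non-zero sheaf over $\mathbb F_p$. ∎

## 5. Some further remarks.

### 5.1. Related results.

**5.1.1. Vanishing without flexibility.** The examples of Sivek [Siv], Ekholm [Ek] and Lazarev–Sylvan [LS] show that weaker vanishing conditions do not imply flexibility. Murphy and Siegel [MS] exhibit the analogous phenomenon for Weinstein domains.

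The closest positive results that we know are those of Lazarev, Sylvan and Tanaka [LST]. They study flexibilization as a localization, up to stabilization and subcritical handles. Theorem A starts from an algebraic hypothesis and attaches no handles.

**5.1.2. Wrapping.** Lemma 3.2.1 is an instance of the microlocal projectors of Tamarkin [Tam] and Chiu [Chi], and of Kuo's description of them as colimits over wrappings [Kuo].

**5.1.3. Generating families.** Using the graph of a generating family to turn a deformation of functions into a stabilized isotopy goes back to Laudenbach [Lau] and Eliashberg–Gromov [EG]. Spectra attached to generating families are studied by Tanaka and Traynor [TT].

**5.1.4. Positive loops.** The passage from a positive loop to a disjunction after multiplication by $S^1$ follows an idea of Polterovich [Pol]. Loose Legendrians admit contractible positive loops [Liu], and Floer theory obstructs such loops [CCD]. The loop in §4.2 is of a different kind. It consists of generating families, and it is positive only where it meets $\Lambda$.

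### 5.2. Some further questions.

**5.2.1. The number of stabilizations.** Is an obstructed Legendrian of dimension at least two already loose? Our $k_0$ depends on how long one must wrap in Lemma 3.4.1. By Theorem A, a counterexample would have to be detected by an invariant that disappears under spinning.

**5.2.2. Coefficients.** In which dimensions are the Morava $K$-theories in Corollary 1.2.2 really needed? We expect that integer coefficients suffice when all Reeb chords have non-negative degree, by a Hurewicz argument. We have not proved this.

**5.2.3. Other ambient manifolds.** The saucer of §2 has to be a sphere, which is why our base is Euclidean. For a general Liouville manifold, the examples of [MS] suggest that twisted sheaves must also be allowed. A dichotomy in that generality would be a natural next step towards the conjecture of [BC].

## References

- **[BC]** P. Biran and O. Cornea. A Lagrangian pictionary. arXiv:2003.07332.
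- **[CCD]** B. Chantraine, V. Colin and G. Dimitroglou Rizell. Positive Legendrian isotopies and Floer theory. *Ann. Inst. Fourier* 69, 2019.
- **[CE]** K. Cieliebak and Y. Eliashberg. Flexible Weinstein manifolds. *MSRI Publ.* 62, 2014.
- **[Che]** Yu. Chekanov. Critical points of quasi-functions and generating families of Legendrian manifolds. *Funct. Anal. Appl.* 30, 1996.
- **[Chi]** S.-F. Chiu. Nonsqueezing property of contact balls. *Duke Math. J.* 166, 2017.
- **[EG]** Y. Eliashberg and M. Gromov. Lagrangian intersection theory: finite-dimensional approach. *Amer. Math. Soc. Transl. Ser. 2*, 186, 1998.
- **[Ek]** T. Ekholm. Non-loose Legendrian spheres with trivial contact homology DGA. *J. Topol.* 9, 2016.
- **[EL]** T. Ekholm and Y. Lekili. Duality between Lagrangian and Legendrian invariants. *Geom. Topol.* 27, 2023.
- **[GKS]** S. Guillermou, M. Kashiwara and P. Schapira. Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems. *Duke Math. J.* 161, 2012.
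- **[GPS]** S. Ganatra, J. Pardon and V. Shende. Microlocal Morse theory of wrapped Fukaya categories. *Ann. of Math.* 199, 2024.
- **[HS]** M. Hopkins and J. Smith. Nilpotence and stable homotopy theory II. *Ann. of Math.* 148, 1998.
- **[JT]** X. Jin and D. Treumann. Brane structures in microlocal sheaf theory. *J. Topol.* 17, 2024.
- **[KS]** M. Kashiwara and P. Schapira. *Sheaves on manifolds.* Springer, 1990.
- **[Kuo]** C. Kuo. Wrapped sheaves. *Adv. Math.* 415, 2023.
- **[Lau]** F. Laudenbach. Engouffrement symplectique et intersections lagrangiennes. *Comment. Math. Helv.* 70, 1995.
- **[Liu]** G. Liu. Positive loops of loose Legendrian embeddings and applications. *J. Symplectic Geom.* 18, 2020.
- **[LS]** O. Lazarev and Z. Sylvan. Prime-localized Weinstein subdomains. *Geom. Topol.* 27, 2023.
- **[LST]** O. Lazarev, Z. Sylvan and H. L. Tanaka. Localization and flexibilization in symplectic geometry. arXiv:2110.11754.
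- **[MS]** E. Murphy and K. Siegel. Subflexible symplectic manifolds. *Geom. Topol.* 22, 2018.
- **[Mu]** E. Murphy. Loose Legendrian embeddings in high dimensional contact manifolds. arXiv:1201.2245.
- **[Pol]** L. Polterovich. *The geometry of the group of symplectic diffeomorphisms.* Birkhäuser, 2001.
- **[PP]** I. Patchkoria and P. Pstrągowski. Adams spectral sequences and Franke's algebraicity conjecture. arXiv:2110.03669.
- **[RS]** M. Robalo and P. Schapira. A lemma for microlocal sheaf theory in the ∞-categorical setting. *Publ. RIMS* 54, 2018.
- **[Siv]** S. Sivek. The contact homology of Legendrian knots with maximal Thurston–Bennequin invariant. *J. Symplectic Geom.* 11, 2013.
- **[STZ]** V. Shende, D. Treumann and E. Zaslow. Legendrian knots and constructible sheaves. *Invent. Math.* 207, 2017.
- **[Tam]** D. Tamarkin. Microlocal condition for non-displaceability. In *Algebraic and analytic microlocal analysis*, Springer, 2018.
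- **[TT]** H. L. Tanaka and L. Traynor. A stable homotopy invariant for Legendrians with generating families. arXiv:2408.01587.
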